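\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rr}{\langle r\rangle}
\newcommand{\D}{\mathbf{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\begin{document}

\title{Global controllability to trajectories for the heat equations\\
with odd power source in any dimension\\ via self-similar fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract .- We prove that the equation $\partial_tu-\Delta u=u^p$, where $p\geq3$ is any odd integer, is globally exactly controllable to trajectories and globally approximately controllable, in any time and any dimension, by a control acting near the boundary. A fast self-similar front first replaces the initial state by rapid oscillations. These oscillations are then made to collapse onto the target. The main estimate uses a logarithmically convex weight in time whose slope avoids the spectrum of the front.

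\section{Introduction and main result}

In this paper, we steer a blowing-up heat equation from an arbitrary bounded state to an arbitrary bounded trajectory, in a time as short as we wish. The controlled solution is constructed near a very large solution, in the spirit of the return method \cite{C1}.

\bigskip

Let $d\geq1$, let $\Omega\subset\R^d$ be a smooth bounded domain, and let $p\geq3$ be an odd integer. We study
\begin{equation}
\left\{
\begin{array}{ll}
\partial_tu-\Delta u=u^p+1_\omega h\ , & \text{in }\Omega\times(0,T)\ ,\\
\partial_nu=0\ , & \text{on }\partial\Omega\times(0,T)\ .
\end{array}\right.\tag{1.1}
\end{equation}
Here $h$ is the control, and $\omega\subset\Omega$ is an open set such that $\Omega\setminus\omega$ is compact, for instance an arbitrarily thin layer along $\partial\Omega$. When $h=0$, every positive solution blows up.

\bigskip

Theorem 1 .- \textit{Let $T>0$ and $u_0\in L^\infty(\Omega)$.}
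\begin{description}
\item[$(i)$] \textit{Let $0\leq T_0<T$ and let $\widehat u$ be a bounded solution of (1.1) on $(T_0,T)$, for some bounded control. There is $h\in L^\infty(\omega\times(0,T))$ such that (1.1) has a bounded solution with}
\[
u(\cdot,0)=u_0\ ,\qquad u(\cdot,T)=\widehat u(\cdot,T)\ .
\]
\item[$(ii)$] \textit{For any $u_T\in C(\overline\Omega)$ and $\delta>0$, the same holds with the final condition $\|u(\cdot,T)-u_T\|_{L^\infty(\Omega)}\leq\delta$.}
\end{description}

In particular, blow-up can always be prevented, and any two steady states can be joined in any time. The boundary condition plays no role in the main part of the proof. Call \textit{free solution} in $O\times(t_0,t_1)$ a bounded function $u\in C([t_0,t_1];L^2(O))$ which satisfies
\[
\cP u:=\partial_tu-\Delta u-u^p=0
\]
in the sense of distributions, nothing being required on $\partial O$. Theorem 1 is deduced from the following result on boundary control.

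\bigskip

Theorem 2 .- \textit{Let $B\subset\R^d$ be a ball, $T>0$, $\delta>0$, $u_0\in L^\infty(B)$ and $u_T\in C(\overline B)$. There is a free solution in $B\times(0,T)$ with $u(\cdot,0)=u_0$ and $\|u(\cdot,T)-u_T\|_{L^\infty(B)}\leq\delta$.}

\bigskip

The proof also gives the boundary version of $(i)$: if $\widehat u$ is a free solution in $\Omega\times(T_0,T)$, continuous up to the boundary, then some free solution in $\Omega\times(0,T)$ joins $u_0$ to $\widehat u(\cdot,T)$.

\bigskip

The usual approach to such problems starts from an observation estimate for the heat equation with a potential $a$, with a constant $e^{K(1+1/T+T\|a\|_\infty+\|a\|_\infty^{2/3})}$. This estimate comes from Carleman inequalities (\cite{FI}, \cite{FZ}) or from logarithmic convexity, as in the work of Buffe and Phung \cite{BP} for the Neumann condition. A fixed point argument then covers nonlinearities which are $o(|u|\log^{3/2}|u|)$ \cite{FZ}. Null controllability was recently proved for $\pm u\log^q(2+|u|)$ with $q<2$ in \cite{LB}, and with $q=2$ in \cite{CEM}. For a power, this approach only gives local results, and the answer depends on the sign. Indeed, if $\Omega\setminus\omega$ contains a ball, Theorem 1 is false for $-u^p$ and for even powers, by local estimates of the kind used in \cite{AT} and \cite{FZ}.

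For the source $u^3$ on an interval, Coron and Tr\'elat \cite{CT} joined steady states in large time. Coron \cite[Open Problems 1 and 2]{C2} asked whether a boundary control can prevent blow-up and reach any trajectory. L\"u and Wang \cite{LW} have just answered positively, with a control at one endpoint only. Theirs is the closest earlier work. They use rapidly oscillating solutions, as we do, but their proof rests on counting zeros and on comparison in nodal intervals, which are specific to $d=1$. Theorems 1 and 2 answer Coron's questions in every dimension and for every odd power, when the control acts along the whole boundary. We do not treat smaller control regions or non-integer powers.

\bigskip

Our reference solution is a plane forward self-similar solution of the type found in \cite{HW}; see \cite{CDNW} for perturbations of a fixed solution of this type. Its front moves with a speed of order $1/\ep$. Behind the front, it oscillates with a frequency which is exponentially large in $1/\ep$, and it has exponentially many unstable modes. If $d\geq2$, each of them is resonant with some transversal frequency. Our main observation is that, because the front slows down, each resonance is crossed only once, from the unstable side to the stable side. This yields a right inverse of the linearized operator which is bounded uniformly in $\ep$.

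Two known devices enter the construction. Convex weights whose slopes lie in spectral gaps come from the theory of unique continuation (see \cite{KT}). Absorbing the phase of a periodic pattern in a change of coordinates is customary for modulated wave trains (see \cite{DSSS}).

\section{Preliminaries}

This section contains five propositions. The first one is a local controllability result, and the others concern functions of one space variable. We set
\[
\alpha=\frac2{p-1}\in(0,1]\ ,\qquad\rr=(1+r^2)^{1/2}\ .
\]
The parameter $\ep>0$ is small. The constants $c,C>0$, and those implied by $O(\cdot)$ and $\asymp$, never depend on $\ep$. If $B$ is a ball, $jB$ is the concentric ball with radius multiplied by $j$.

\bigskip

Proposition 1 .- \textit{There is $K_0=K_0(d)$ with the following property. Given a ball $B$ of radius $R$ and $A>0$, there is $c>0$ such that, if $0<\tau\leq R^2$, $\|\widehat u\|_{L^\infty(B\times(0,\tau))}\leq A$ and $\|z_0\|_{L^\infty(B)}\leq ce^{-K_0R^2/\tau}$, then there is $z\in C([0,\tau];L^2(B))$ with $|z|\leq1$ and}
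\[
\partial_tz-\Delta z=(\widehat u+z)^p-\widehat u^p\ \text{ in }B\times(0,\tau)\ ,\quad z(\cdot,0)=z_0\ ,\quad z(\cdot,\tau)=0\ .
\]

Proof .- We use \cite[Theorem 3.1]{FZ}: in a smooth bounded domain, the Dirichlet problem for $\partial_tz-\Delta z+az=h$ is driven from $z_0$ to $0$ in time $\tau$ by a control supported in a given open subset, with
\[
\|h\|_\infty\leq e^{K_0\left(1+\frac1\tau+\tau+(\tau^{1/2}+\tau)\|a\|_\infty+\|a\|_\infty^{2/3}\right)}\|z_0\|_{L^2}\ ,
\]
where $K_0$ depends only on the two sets. After a dilation, apply this in $2B$ with control in $2B\setminus\overline B$, extending $\widehat u$ and $z_0$ by zero. For $|y|\leq1$, take $a=-\sum_{i=0}^{p-1}(\widehat u+y)^i\widehat u^{p-1-i}$. Consider the solutions which vanish at time $\tau$ and whose controls are bounded by $C_{A,R}e^{K_0R^2/\tau}\|z_0\|_\infty$. They form a non-empty convex set, and they satisfy $|z|\leq1$ if $c$ is small. This set stays in a fixed compact subset of $L^2$ and has a closed graph as a function of $y$. Kakutani's theorem gives $z$.

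\bigskip

Let $S$ be the periodic solution of $S''+S^p=0$, $S(0)=0$, $S'(0)=1$. Put
\[
b(\theta)=1-\ep\theta\ ,\quad\rho(\theta)=e^{-\int_0^\theta b}\ ,\quad k_*=\rho^{-1/(2\alpha+1)}\ ,\qquad|\theta|\leq\frac1{2\ep}\ .
\]
Then $\frac12\leq b\leq\frac32$, so that $k_*$ increases exponentially. The next result describes the front.

\bigskip

Proposition 2 .- \textit{There is a solution of}
\begin{equation}
W''-bW'+\alpha\ep W+W^p=0\ ,\qquad|\theta|\leq1/(2\ep)\ ,\tag{2.1}
\end{equation}
\textit{with the following properties.}
\begin{description}
\item[$(i)$] \textit{$W(0)^{p-1}=\frac18$. For $\theta\leq0$, $W>0$ and $\frac23b\leq W'/W\leq2$.}
\item[$(ii)$] \textit{For $\theta\geq0$, $W=k^\alpha S(\phi)$ and $W'=k^{\alpha+1}S'(\phi)$, where $k\asymp k_*$ and}
\begin{equation}
\frac{k'}k=\frac{S'}{\alpha+1}\Big(bS'-\frac{\alpha\ep S}k\Big)\ ,\qquad
\phi'=k-\frac{\alpha S}{\alpha+1}\Big(bS'-\frac{\alpha\ep S}k\Big)\ .\tag{2.2}
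\end{equation}
\end{description}

Proof .- Start at $-1/(2\ep)$ with $W>0$ and $W'=bW$. The quotient $y=W'/W$ solves $y'=by-y^2-\alpha\ep-W^{p-1}$. Hence the inequalities $\frac23b\leq y\leq2$ persist as long as $\theta\leq0$ and $W^{p-1}\leq\frac18$. We obtain $(i)$ by increasing the initial value from $0$ until $W(0)^{p-1}=\frac18$.

For $\theta\geq0$, define $k^{2\alpha+2}=W'^2+\frac2{p+1}W^{p+1}$. The formulas in $(ii)$ then define $\phi$, and (2.2) follows by differentiation. The energy $k^{2\alpha+2}+\alpha\ep W^2$ has derivative $2bW'^2$, so $k\geq c$. While $k$ remains below a given constant, this energy gains a fixed amount on each unit interval, by compactness. Therefore $k$ reaches any given constant for some bounded $\theta$. Next, the identity $(2\alpha+1)S'^2=\alpha+1+\alpha(SS')'$ and (2.2) give
\[
\frac d{d\theta}\Big(\log(k^{2\alpha+1}\rho)-\frac{\alpha bSS'}{(\alpha+1)k}\Big)=O(1/k)\ .
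\]
Once $k$ is large, it thus grows exponentially and the right-hand side has a bounded integral. This proves $k\asymp k_*$.

\bigskip

We set $k=k(0)$ for $\theta\leq0$. Then $|W^{(j)}|\leq C_jk^{\alpha+j}$ and $|W''+W^p|\leq Ck^{\alpha+1}$. For $\theta\geq0$, (2.2) gives
\begin{equation}
\phi'=k+O(1)\ ,\qquad|k'|+|\phi''|\leq Ck\ ,\qquad|k''|+|\phi'''|\leq Ck^2\ .\tag{2.3}
\end{equation}
Fix a constant $\theta_0$ so large that, for $\theta\geq\theta_0$, $\phi'\geq k/2$ and
\[
J:=(1+\alpha)W'^2-\alpha WW''\asymp k^{2\alpha+2}\ .
\]
A \textit{cell} is an interval between two consecutive zeros of $W$ beyond $\theta_0$. Its length is $\asymp1/k$, and it contains exactly one zero of $W'$. Let $I=[\theta_-,\theta_+]$, where $\theta_-=-1/(2\ep)$ and $\theta_+$ is the last zero of $W$. The operator
\[
Lv=v''-bv'+(\alpha\ep+pW^{p-1})v\ ,\qquad(v'W'-vW'')(\theta_-)=0\ ,\quad v(\theta_+)=0\ ,
\]
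is self-adjoint in $L^2(I,\rho\,d\theta)$, whose norm is denoted by $\|\cdot\|_\rho$. As a differential expression, it satisfies $LW'=-\ep W'$ and $LW=(p-1)W^p$.

For $v$ in the domain of $L$, we write $g=(L+\ep)v$. On $[\theta_0,\theta_+]$ we define a local translation $X$ and a local dilation $\beta$ by
\[
v=XW'+\alpha\beta W\ ,\qquad v'=XW''+(1+\alpha)\beta W'\ .
\]
Then $v'W'-vW''=J\beta$ and $X(\theta_+)=0$. With $\widetilde g=g-\beta(W''+W^p)$, differentiation gives $\beta'=W'\widetilde g/J$ and $X'=\beta-\alpha W\widetilde g/J$. Consequently,
\begin{equation}
|\beta'|+k|X'-\beta|\leq C\cE\ ,\qquad\cE:=|\beta|+k^{-\alpha-1}|g|\ .\tag{2.4}
\end{equation}

\bigskip

Proposition 3 .- \textit{Let $v$ be in the domain of $L$, and $Z(\theta)=-\int_\theta^{\theta_+}\beta$.}
\begin{description}
\item[$(i)$] \textit{$\|v\|_\rho+\sup_I\rho^{1/2}|v|\leq C\|g\|_\rho$ .}
\item[$(ii)$] \textit{On $[\theta_0,\theta_+]$, we have $(\rho JZ')'=\rho W'g$ and}
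\[
k^{1/2}|Z|+k^{1/2-\alpha}|v-ZW'|\leq C\|g\|_\rho\ .
\]
\item[$(iii)$] \textit{There is $\sigma_0>0$, independent of $\ep$, such that $L$ has no eigenvalue in $[-4\sigma_0^2,4\sigma_0^2]$. For every $r\geq0$, it has at most $C$ eigenvalues in $[r^2,(r+1)^2]$.}
\end{description}

Proof .- By the boundary condition at $\theta_-$,
\[
\mathcal W:=\rho(v'W'-vW'')=\int_{\theta_-}^\theta\rho W'g\ .
\]
Let $a=k^{1/2}$ for $\theta\geq0$ and $a=\rho^{1/2}W$ for $\theta<0$. By Proposition 2, $\rho^{1/2}|W'|\leq Ca$, and $a(\theta')\leq Ce^{-c(\theta-\theta')}a(\theta)$ for $\theta'\leq\theta$. By Young's inequality, the norm of $\mathcal W/a$ in $L^2\cap L^\infty$ is at most $C\|g\|_\rho$. Since $\rho J\asymp k$, the same holds for $k^{1/2}\beta$ on $[\theta_0,\theta_+]$, and $\|k^{1/2}\cE\|_{L^2}\leq C\|g\|_\rho$.

Integrating from $\theta_+$ and using (2.4), we get the same $L^2\cap L^\infty$ bound for $k^{1/2}Z$ and for $k^{3/2}(X-Z)$. This proves $(ii)$, and $(i)$ on $[\theta_0,\theta_+]$. On $[0,\theta_0]$, we solve the differential equation from $\theta_0$. On $[\theta_-,0]$, we integrate $(v/W')'=\mathcal W/(\rho W'^2)$ from $0$ and use Young's inequality again. This proves $(i)$, which implies the first assertion of $(iii)$.

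By Sturm's theorems, the number of eigenvalues above $r^2$ is, up to $O(1)$, the number of zeros in $I$ of any non-zero real solution of $Lv=r^2v$. Also, $W'$ vanishes between two of these zeros. We must show that at most $O(1)$ zeros are lost when $r$ is replaced by $r+1$. Fix a large constant $K$ and divide $I$ into three parts.

Where $\theta\leq0$ or $k_*\leq r/K$, there are at most two zeros, because $W'>0$ or $\alpha\ep+pW^{p-1}<r^2$.

On a cell where $k_*\geq K(r+1)$, we have $\int\rho WLW\geq ck^2\int\rho W^2>(r+1)^2\int\rho W^2$. So every such cell contains a zero, for $r$ and for $r+1$. Both numbers of zeros are then equal to the number of cells, up to $O(1)$.

The remaining part contains $O(1)$ zeros if $r$ is bounded. If $r$ is large, then $k\asymp r$ there. By (2.3), $y=(\rho\phi')^{1/2}v$ satisfies, as a function of $\phi$,
\[
y''+\big(pS^{p-1}(\phi)-r^2k^{-2}+O(1/r)\big)y=0\ .
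\]
By (2.2), a shift of $\phi$ by $j$ periods of $S$ increases $k$ by an amount $\asymp j$. For a large fixed $j$, the shifted coefficient for $r+1$ is therefore larger than the coefficient for $r$. We conclude by Sturm's comparison theorem, since $j$ periods contain $O(1)$ zeros.

\bigskip

We now remove from $v$ the part which comes from a change of coordinates. Set
\[
E\Xi=\Xi W'+\alpha\Xi'W\ .
\]
Let $\overline f(\theta)$ be the mean of $|f|$ over the points of $I$ at distance at most $C_0/k(\theta)$ from $\theta$, with $C_0$ so large that this interval covers the cells within two cells of $\theta$.

For each cell $I_j$, choose a smooth probability density $\pi_j$ with compact support inside $I_j$. Choose also a smooth partition of unity $(\chi_j)$ on the union of the cells, $\chi_j$ being supported in $I_j$ and its two neighbors. These functions are taken smooth at the scale $1/k$, that is, each derivative costs a factor $Ck$. Put
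\[
\cT v(\theta)=\sum_j\chi_j(\theta)\int\big(X(\theta')+\beta(\theta')(\theta-\theta')\big)\pi_j(\theta')\,d\theta'\ .
\]
Expressing $X,\beta$ in terms of $v,v'$ and integrating by parts, we find
\begin{equation}
|(\cT v)^{(i)}|\leq Ck^{i-\alpha-1}\overline v\ ,\qquad0\leq i\leq3\ .\tag{2.5}
\end{equation}
Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. For $r\geq0$ and a large constant $K$, define on $I$
\begin{equation}
\Xi=-\chi\Big(\frac{k_*}{K\rr}\Big)\cT v\ ,\qquad z=v+E\Xi\ ,\tag{2.6}
\end{equation}
and
\[
\begin{array}{ll}
\mathcal D_r(v)= & k\big(\rr^2|\Xi|+\rr|\Xi'|+|\Xi''|\big)+|\Xi'''|\\[3pt]
& +\,k^{-\alpha}\big((k+r)^2|z|+(k+r)|z'|+|z''|\big)\ .
\end{array}
\]

\bigskip

Proposition 4 .- \textit{For $v$ in the domain of $L$, uniformly in $r\geq0$,}
\begin{description}
\item[$(i)$] $\|k^{\alpha-1}\mathcal D_r(v)\|_\rho\leq C\big(\rr\|v\|_\rho+\|(L-r^2)v\|_\rho\big)$ ,
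\item[$(ii)$] $\mathcal D_r(v)(\theta)\leq Ck^{-\alpha}\sup_{|\theta'-\theta|\leq1}\big(\rr^2|v|+|Lv|\big)(\theta')$ .
\end{description}

Proof .- Consider first the region $k_*\leq2K\rr$. On the part of it where $\Xi\neq0$, we have $k\asymp\rr$. By (2.5),
\[
\mathcal D_r(v)\leq Ck^{-\alpha}\big(\rr^2(|v|+\overline v)+\rr|v'|+|v''|\big)\ ,
\]
the term $\overline v$ being needed only on that part. Since $W^{p-1}\leq C\rr^2$ here, $(ii)$ follows by interpolation. For $(i)$, let $\varpi=\rr/(k(k+\rr))$ and $f=v''-bv'-r^2v$. Note that $|\varpi'|\leq C\varpi$ and that the coefficient $W''/W'$ in the condition at $\theta_-$ is bounded. Multiplication of $f$ by $\rho\varpi^2v$ and an integration by parts give
\[
\rr^2\|\varpi v\|_\rho+\rr\|\varpi v'\|_\rho+\|\varpi v''\|_\rho\leq C\big(\|\varpi f\|_\rho+\rr\|\varpi v\|_\rho\big)\ .
\]
This is enough, because $\varpi\leq C$ and $\varpi k^2\leq\rr$ on $I$, while $\varpi\asymp1/k$ in the region considered.

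Now let $k_*\geq2K\rr$ and write $Y=\cT v=-\Xi$. By (2.4), the $j$-th affine function $A_j$ in the definition of $\cT v$ satisfies $k^2|A_j-X|+k|A_j'-\beta|\leq C\overline\cE$ on the support of $\chi_j$. Since $\sum\chi_j=1$,
\[
k^2|Y-X|+k|Y'-\beta|+|Y'|+|Y''|+k^{-1}|Y'''|\leq C\overline\cE\ .
\]
Moreover,
\[
\begin{array}{rl}
z= & (X-Y)W'+\alpha(\beta-Y')W\ ,\\[2pt]
z'= & (X-Y)W''+(1+\alpha)(\beta-Y')W'-\alpha Y''W\ ,\\[2pt]
(L+\ep)z= & g-\big((1+2\alpha)Y''+bY'\big)W'-\alpha(Y'''-bY''-\ep Y')W\ .
\end{array}
\]
We also have $|Y'|\leq C(\overline\beta+k^{-\alpha-2}\overline g)$ by (2.4). With (2.5), these relations yield
\begin{equation}
\mathcal D_r(v)\leq Ck^{-\alpha}\big(\rr^2\overline v+|g|+\overline g\big)+Ck\rr\overline\beta\ .\tag{2.7}
\end{equation}
The equation $(L+\ep)v=g$, on an interval of length $\asymp1/k$, gives
\begin{equation}
k|X|+\overline\beta\leq Ck^{-\alpha}\big(\overline v+k^{-2}\overline g\big)\ .\tag{2.8}
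\end{equation}
Since $k^{-1}|g|\leq C(|(L-r^2)v|+\rr|v|)$ in this region, $(i)$ follows.

Finally, on an interval of length $\delta/\rr$, (2.4) implies
\[
\sup|\beta|\leq2\delta^{-1}\rr\sup|X|+C(\delta+K^{-1})\rr^{-1}\sup\cE\ .
\]
For $\delta$ small and $K$ large, the term $|\beta|$ contained in $\cE$ is absorbed by the left-hand side. Then (2.7) and (2.8) give $(ii)$.

\bigskip

Our last preliminary result describes the collapse of $S$.

\bigskip

Proposition 5 .- \textit{There are $\eta>0$ and smooth functions $H(t,\phi)$, $G(t,\phi)$ on $\R^2$, periodic in $\phi$, which solve}
\[
\partial_tH-\partial_\phi^2H=H^p\ ,\qquad\partial_tG-\partial_\phi^2G=pH^{p-1}G\ .
\]
\textit{With all their derivatives, $H-S$ and $G$ are $O(e^{\eta t})$ for $t\leq0$, while $H$ and $G-1$ are $O(e^{-\eta t})$ for $t\geq0$.}

\bigskip

Proof .- Let $P$ be the first positive zero of $S$. The largest Dirichlet eigenvalue $\mu_1$ of $\partial_\phi^2+pS^{p-1}$ on $(0,P)$ is positive, as one sees by testing with $S$. Let $e_1>0$ be an eigenfunction. A contraction in Duhamel's formula from $-\infty$ gives a solution $H=S-e^{\mu_1t}e_1+O(e^{2\mu_1t})$ of the Dirichlet problem. We extend it to an odd $2P$-periodic solution. By parabolic regularity, the expansion can be differentiated.

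Thus $0<H<S$ and $\partial_tH<0$ on $(0,P)$ for very negative $t$, hence for all $t$ by the maximum principle. By scaling, $S$ is the only positive steady state on $(0,P)$. So $H$ tends to $0$, and it does so exponentially.

In the same way, the largest periodic eigenvalue of $\partial_\phi^2+pS^{p-1}$ is positive and produces a solution $G>0$ which decays exponentially at $-\infty$. The potential $pH^{p-1}$ is non-negative and decays exponentially at $+\infty$. Hence $G$ converges exponentially to a positive constant, which we normalize to $1$.

\section{Proof of Theorems 1 and 2}

The proof has seven steps. Steps 1 to 6 establish the following claim.

\medskip

\textit{The conclusion of Theorem 2 holds with $T$ replaced by some time $\tau\in(0,\delta)$.}

\medskip

Step 1 writes the equation in coordinates attached to the oscillations of the front. Step 2 defines the weights and the norms, and Step 3 solves the linearized equation. In Step 4, the front crosses the initial state. In Step 5, we build a second solution, which falls from the oscillating state onto the target. Step 6 connects the two solutions. Step 7 deduces both theorems from the claim.

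\subsection{Step 1: Change of variables}

We may assume $u_T\in C_c^\infty(\R^d)$. The equation is invariant under translations and under $u\mapsto a^\alpha u(ax,a^2t)$. So we may also assume that $B$ has center $(\frac54,0,\dots,0)$ and radius $R\leq\frac1{80}$. The radius will be fixed in Steps 4 and 5, in terms of $d$ and $p$ only. Write $x=(x_1,x')$.

Extend $u_0$ by zero to a cube of side $2\pi$, then periodically. For some small $\tau_0<\delta/2$, the Cauchy problem with this datum at time $-\tau_0$ has a bounded solution $\overline u$ on $[-\tau_0,\tau_0]$. The usual contraction argument works for bounded holomorphic functions on $|\mathrm{Im}\,x|<\sqrt{t+\tau_0}$. Hence there is $\kappa>0$ such that, for $0\leq t\leq\tau_0$, all derivatives of $\overline u$ are bounded and holomorphic in $|\mathrm{Im}\,x'|\leq3\kappa$. From now on, constants may depend on $\overline u$ and $u_T$.

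For $s\leq1/\ep$, set
\begin{equation}
t=\frac\ep2e^{2\ep s}\ ,\quad x_1=e^{\ep s}(1-\ep\xi)\ ,\quad\lambda=\frac{e^{-\ep s}}\ep\ ,\quad u=\lambda^\alpha w(s,\xi,x')\ .\tag{3.1.1}
\end{equation}
With $\nabla'=\lambda^{-1}\nabla_{x'}$ and $\Delta'=\nabla'\cdot\nabla'$, we have
\[
\lambda^{-\alpha-2}\cP u=\partial_sw+b(\xi)\partial_\xi w-\alpha\ep w-\partial_\xi^2w-\Delta'w-w^p\ .
\]
By (2.1), $W(\xi)$ is a solution. Let $\overline w$ be the function $\lambda^{-\alpha}\overline u$ multiplied by a smooth cut-off equal to $1$ for $\xi\leq-1$ and to $0$ for $\xi\geq0$.

Our unknown is a pair $U=(\Xi,z)$ of real functions of $(s,\theta,x')$, with $\theta\in I$, which are $2\pi$-periodic in $x'$. The function $\Xi$ is small and vanishes for $\theta\leq0$. The pair defines $w$, and therefore $u$, by
\begin{equation}
w(s,\theta+\Xi,x')=m^\alpha V\ ,\qquad V=W+\overline w+z\ ,\qquad m=\frac{\sqrt{1+|\nabla'\Xi|^2}}{1+\partial_\theta\Xi}\ .\tag{3.1.2}
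\end{equation}
Let $\cF(U)=k^{-\alpha}(\lambda m)^{-\alpha-2}\cP u$, viewed as a function of $(s,\theta,x')$. In these variables, $\partial_\xi$, $\nabla'$ and $\partial_s$ become
\[
D_1=(1+\partial_\theta\Xi)^{-1}\partial_\theta\ ,\qquad\nabla'-(\nabla'\Xi)D_1\ ,\qquad\partial_s-(\partial_s\Xi)D_1\ .
\]
The factor $m^\alpha$ is chosen so that $\partial_\theta^2V$ and $V^p$ receive the same coefficient. With $\nabla=(\partial_\theta,\nabla')$, we obtain
\begin{equation}
\begin{array}{ll}
k^\alpha\cF(U)= & -\partial_\theta^2V-V^p+(1+a_0)(\partial_sV-\Delta'V)+a_1\cdot\nabla'\partial_\theta V\\[3pt]
& +\,(b+a_2)\partial_\theta V+a_3\cdot\nabla'V-(\alpha\ep+a_4)V\ .
\end{array}\tag{3.1.3}
\end{equation}
Here $a_0,\dots,a_3$ are analytic functions of $(\Xi,\nabla\Xi,\nabla^2\Xi,\partial_s\Xi)$ which vanish at $0$, with bounds uniform in $\theta$ and $\ep$. The function $a_4$ is the sum of such a function and of a linear form in $(\nabla^3\Xi,\nabla\partial_s\Xi)$ whose coefficients are analytic in $\nabla\Xi$.

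Introduce the list
\[
\begin{array}{ll}
\D=\D(U)=\big( & k\Xi,\ k\nabla\Xi,\ k\nabla^2\Xi,\ k\partial_s\Xi,\ \nabla^3\Xi,\ \nabla\partial_s\Xi,\\[3pt]
& k^{2-\alpha}z,\ k^{1-\alpha}\nabla z,\ k^{-\alpha}\nabla^2z,\ k^{-\alpha}\partial_sz\ \big)\ .
\end{array}
\]
We claim that
\begin{equation}
\cF(U)=\cF(0)+k^{-\alpha}(\partial_s-L-\Delta')(z-E\Xi)+k^{-1}\mathcal R(\overline w,\D)\ ,\tag{3.1.4}
\end{equation}
where $\mathcal R$ is a power series in which every monomial has degree at least two and contains a factor $\D$. Its coefficients are functions of $\theta$, and those of degree $j$ are bounded by $C^j$.

Indeed, when $\overline w=0$, the first order variation of $w$ in (3.1.2) is $z-E\Xi$. Since $W$ is a solution, this gives the linear term. The nonlinear terms of (3.1.3) have the following sizes as series in $\D$:
\begin{itemize}
\item those coming from $V^p$ are $O(k^{\alpha-2})$;
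\item the products of some $a_i$ with $z$ or its derivatives are $O(k^{\alpha-1})$;
\item the nonlinear part of $a_2$ is $O(k^{-2})$ and multiplies $W'=O(k^{\alpha+1})$;
\item the nonlinear part of $a_4$ is $O(k^{-1})$ and multiplies $W=O(k^\alpha)$.
\end{itemize}
Finally, where $\overline w\neq0$, we have $\Xi=0$ and $k\asymp1$. This proves (3.1.4).

\subsection{Step 2: The weight functions}

Expand in Fourier series, $f=\sum_{\ell\in\mathbb Z^{d-1}}f_\ell\,e^{i\ell\cdot x'}$. If $d=1$, there is only the mode $\ell=0$. On the mode $\ell$, $-\Delta'$ is the multiplication by $r^2$, where
\[
r=r_\ell(s)=\ep e^{\ep s}|\ell|\ .
\]
The essential fact is that $r$ is non-decreasing in $s$.

Let $\Sigma$ be the set of the square roots of the positive eigenvalues of $L$, and let $\sigma\leq\sigma_0$ be small. By Proposition 3 $(iii)$, the components $(r_1,r_2)$ of the open $\sigma$-neighborhood of $\Sigma$ lie in $(\sigma_0,+\infty)$ and have length at most $C\sigma$.

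Define $\widehat r=r$ outside these components. On $(r_1,r_2)$, let $\widehat r=r_1$ up to a certain point and $\widehat r=r_2$ afterwards, the point being chosen so that $\int_{r_1}^{r_2}(r^2-\widehat r^{\,2})\frac{dr}r=0$. Then $\widehat r$ is a non-decreasing function of $r$, and
\begin{equation}
\mathrm{dist}(\widehat r,\Sigma)\geq\sigma\ ,\qquad|\widehat r-r|\leq C\sigma\ ,\qquad\widehat r^{\,2}\geq r^2/2\ .\tag{3.2.1}
\end{equation}
The function $\Gamma(r)=\int_0^r(r^2-\widehat r^{\,2})\frac{dr}r$ vanishes on $[0,\sigma_0]$, and it satisfies $0\leq\Gamma\leq C\sigma^2$ and $|\Gamma'|\leq C\sigma$. So far, $C$ does not depend on $\sigma$. With $\ell_*=\sigma_0/(6\ep)$, set
\[
\gamma_\ell(s)=\kappa\min(|\ell|,\ell_*)+\ep^{-1}\Gamma(r_\ell(s))\ .
\]
If $\sigma$ is small enough in terms of $\kappa$, then for $s\leq1/\ep$,
\begin{equation}
\gamma_\ell'=r^2-\widehat r^{\,2}\ ,\qquad0\leq\gamma_\ell\leq\min(2\kappa|\ell|,C/\ep)\ ,\qquad\gamma_{\ell_1+\ell_2}\leq\gamma_{\ell_1}+\gamma_{\ell_2}\ .\tag{3.2.2}
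\end{equation}
Only the last inequality needs a proof. It is clear if $\Gamma(r_{\ell_1+\ell_2})=0$. Otherwise $|\ell_1+\ell_2|\geq2\ell_*$, and we may assume $|\ell_1|\geq\ell_*$. Then
\[
\gamma_{\ell_1+\ell_2}-\gamma_{\ell_1}\leq C\min(\sigma|\ell_2|,\sigma^2/\ep)\leq\kappa\min(|\ell_2|,\ell_*)\leq\gamma_{\ell_2}\ .
\]
We now fix $\sigma$.

For $q\in\{2,\infty\}$, define
\[
\|f\|_{j,q}=\sum_\ell\ \sup_{s_0\leq1/\ep}\ \sum_{i=0}^j\big\|e^{\gamma_\ell}\langle r_\ell\rangle^{j-i}\partial_s^if_\ell\big\|_{L^q((s_0-1,s_0)\times I)}\ .
\]
Let $M\geq6$ be an integer. By (3.2.2) and Leibniz's rule, for $j\leq2M$ and any weight $\varpi(\theta)\geq0$,
\begin{equation}
\|\varpi f_1f_2\|_{j,q}\leq C\big(\|\varpi f_1\|_{j,q}\|f_2\|_{M,\infty}+\|f_1\|_{M,\infty}\|\varpi f_2\|_{j,q}\big)\ .\tag{3.2.3}
\end{equation}
The left-hand side is also at most $C\|\varpi f_1\|_{j,q}\|f_2\|_{2M,\infty}$. The norms of the unknown and of the source are
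\[
\begin{array}{l}
\|U\|_\cX=\|\rho^{1/2}k^{\alpha-1}\D\|_{2M,2}+\|k^{-1/2}\D\|_{M+2,\infty}+\|\D\|_{M,\infty}\ ,\\[4pt]
\|\Phi\|_\cY=\|\rho^{1/2}k^\alpha\Phi\|_{2M,2}+\|k^{1/2}\Phi\|_{M+2,\infty}\ .
\end{array}
\]

The analyticity of $\overline u$ gives $\|\overline w\|_{2M,\infty}\leq C\ep^\alpha$. The function $\cF(0)$ vanishes for $\theta\geq0$. For $\theta\leq-1$, it equals $k^{-\alpha}(W^p+\overline w^p-(W+\overline w)^p)$, which is a multiple of $W\overline w$. Since $\rho^{1/2}W\leq Ce^{\theta/6}$ there,
\begin{equation}
\|\cF(0)\|_\cY\leq C\ep^\alpha\ .\tag{3.2.4}
\end{equation}
Let $\mathcal N(U)$ be the last term of (3.1.4). Applying (3.2.3) to each monomial, we find, for $U,U'$ in a small ball of $\cX$ independent of $\ep$,
\begin{equation}
\|\mathcal N(U)-\mathcal N(U')\|_\cY\leq C\big(\ep^\alpha+\|U\|_\cX+\|U'\|_\cX\big)\|U-U'\|_\cX\ .\tag{3.2.5}
\end{equation}

\subsection{Step 3: Solve the linearized equation}

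Proposition 6 .- \textit{Let $\Phi\in\cY$ vanish for $s\geq1/\ep-1$. There is $(\Xi,z)=\mathcal G\Phi$, depending linearly on $\Phi$, such that}
\[
k^{-\alpha}(\partial_s-L-\Delta')(z-E\Xi)=\Phi\ ,\qquad\|\mathcal G\Phi\|_\cX\leq C\|\Phi\|_\cY\ .
\]

Proof .- The norms are sums over $\ell$, and our construction is real and depends only on $|\ell|$. So we treat a single mode, with $\Phi_\ell$ real and $\|\Phi\|_\cY=1$, and we drop the index $\ell$. We shall solve
\begin{equation}
\partial_sv-Lv+r^2v=F:=k^\alpha\Phi\tag{3.3.1}
\end{equation}
and define $(\Xi,z)$ by (2.6) with $r=r(s)$.

\medskip

\textit{The $L^2$ estimate.} Expand $F$ in eigenfunctions of $L$. For the eigenvalue $\mu$, the equation is
\[
(e^\gamma v_\mu)'=(\mu-\widehat r^{\,2})e^\gamma v_\mu+e^\gamma F_\mu\ .
\]
Put $\Theta(s)=|\mu-r^2|+\rr$. By (3.2.1) and Proposition 3 $(iii)$, $|\mu-\widehat r^{\,2}|\geq c\Theta$. Moreover, $\mu-\widehat r^{\,2}$ is non-increasing in $s$.

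If it is always negative, we integrate forward from $-\infty$. If it is always positive, we integrate backward from $1/\ep$. Otherwise, it jumps from positive to negative values at some $s_\mu$. In that case, we split $F_\mu$ in two by a smooth cut-off varying on the interval $|s-s_\mu|\leq1/\langle r(s_\mu)\rangle$. We integrate the later part forward and the earlier part backward. On that interval, $|\mu-\widehat r^{\,2}|+\Theta\leq C\rr$.

In all cases, the kernel which maps $e^\gamma F_\mu$ to $e^\gamma v_\mu$ is bounded by $C\exp(-c|\int_{s'}^s\Theta|)$. Since $|\Theta'|\leq3\ep\Theta^2$, Schur's test gives
\[
\|\varpi\Theta e^\gamma v_\mu\|_{L^2(ds)}\leq C\|\varpi e^\gamma F_\mu\|_{L^2(ds)}
\]
for $\varpi=\rr^je^{-c_1|s-s_0|}$, with $j\leq2M$ and $c_1>0$ small and fixed.

The derivatives $\partial_s^i$ of each part solve the same equation in the same direction. Each derivative of the cut-off costs $\rr$. The additional source is bounded by $Cr^2\sum_{j<i}|\partial_s^jv_\mu|$, and $r^2\rr^{2M-i}\leq\Theta\rr^{2M-j}$ for $j<i$. We argue by induction on $i$ and sum the squares over $\mu$. This shows that $\rr\partial_s^iv$ and $(L-r^2)\partial_s^iv$, multiplied by $e^\gamma\rr^{2M-i}\rho^{1/2}$, are bounded in $L^2((s_0-1,s_0)\times I)$ for $i\leq2M$. With (3.3.1),
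\begin{equation}
\|\rho^{1/2}v\|_{2M+1,2}\leq C\ .\tag{3.3.2}
\end{equation}

Since $r\leq Ck$ on the support of $\Xi$, (2.5) gives
\begin{equation}
|\D|\leq C\mathcal D_r(v)+Ck^{-\alpha}\big(|\partial_sv|+\overline{\partial_sv}+\overline v\big)\ ,\tag{3.3.3}
\end{equation}
where the means occur only on the support of the cut-off in (2.6). The same bound holds for $\partial_s^i\D$ in terms of $\partial_s^jv$, $j\leq i$. The only new terms come from derivatives of that cut-off. They are supported where $k\asymp\rr$, and are bounded there by $Ck^{-\alpha}\rr^2\overline{\partial_s^jv}$. Proposition 4 $(i)$ now gives $\|\rho^{1/2}k^{\alpha-1}\D\|_{2M,2}\leq C$.

\medskip

\textit{The pointwise estimates.} We have $g=(L+\ep)v=(\partial_s+r^2+\ep)v-F$ and $M+7\leq2M+1$. Thus $\|\rho^{1/2}g\|_{M+5,2}\leq C$ by (3.3.2). Since $|\gamma'|\leq C\rr$, Sobolev's inequality in $s$ and Proposition 3 yield
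\begin{equation}
\|\rho^{1/2}v\|_{M+4,\infty}+\|k^{1/2}Z\|_{M+4,\infty}+\|k^{1/2-\alpha}(v-ZW')\|_{M+4,\infty}\leq C\ ,\tag{3.3.4}
\end{equation}
the last two norms being taken over $[\theta_0,\theta_+]$.

We must gain a factor $k^{1/2}$ on $Z$. By Proposition 3 $(ii)$,
\[
\rho W'^2(\partial_s+r^2+\ep)Z-(\rho JZ')'=\rho W'\big(F-(\partial_s+r^2+\ep)(v-ZW')\big)\ .
\]
Unlike (3.3.1), this equation has no unstable mode. Recall that $\rho|W'|k^\alpha\leq C$. For $i\leq M+2$, the function $y_i=e^\gamma\rr^{M+2-i}\partial_s^iZ$ therefore satisfies
\[
\big|\rho W'^2(\partial_s+q_i)y_i-(\rho Jy_i')'\big|\leq Ck^{-1/2}+C\rho W'^2r^2\sum_{j<i}|y_j|\ ,
\]
where
\[
q_i=\widehat r^{\,2}+\ep-(M+2-i)\ep r^2\rr^{-2}\geq\ep+r^2/4\ .
\]
Also, $y_i(\theta_+)=0$, and $|y_i|\leq C$ by (3.3.4). Introduce the barrier
\[
y_*(\theta)=\int_\theta^{\theta_+}\frac1{\rho J(\theta')}\Big(1+\int_{\theta_0}^{\theta'}k^{-1/2}\Big)d\theta'\ .
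\]
It satisfies $-(\rho Jy_*')'=k^{-1/2}$, $y_*(\theta_0)\geq c$ and $0\leq y_*\leq C/k$.

We show by induction on $i$ that $|y_i|\leq C_iy_*$. For $C_i$ large, $\pm y_i-C_iy_*$ is a subsolution, and its positive part $y^+$ vanishes at both ends. Multiplication by $y^+$ gives
\[
\Big(\frac d{ds}+2\ep\Big)\int_{\theta_0}^{\theta_+}\rho W'^2(y^+)^2\leq0\ .
\]
The integral is bounded as $s\to-\infty$, so $y^+=0$.

Hence $\|kZ\|_{M+2,\infty}\leq C$. Together with (3.3.4), this gives
\[
\|k^{-\alpha-1/2}v\|_{M+4,\infty}+\|k^{-\alpha}v\|_{M+2,\infty}\leq C\ .
\]
Finally, we use (3.3.3), Proposition 4 $(ii)$ and $Lv=\partial_sv+r^2v-F$. They yield $\|k^{-1/2}\D\|_{M+2,\infty}+\|\D\|_{M,\infty}\leq C$, and Proposition 6 is proved.

\subsection{Step 4: Send the front across the initial state}

Proposition 7 .- \textit{For each $M\geq6$, there are $\delta_0,C>0$ such that the following holds for small $\ep$. If $\|U\|_\cX+\|\Phi\|_\cY\leq\delta_0$, there is $U'$ with}
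\[
\|U'-U\|_\cX\leq C\|\Phi\|_\cY\ ,\qquad\cF(U')=\cF(U)-\Phi\ \text{ for }s\leq1/\ep-2\ .
\]

Proof .- Let $\zeta(s)$ be a smooth cut-off equal to $1$ for $s\leq1/\ep-2$ and to $0$ for $s\geq1/\ep-1$. By (3.2.5) and Proposition 6, the map
\[
\Psi\mapsto-\zeta\big(\Phi+\mathcal N(U+\mathcal G\Psi)-\mathcal N(U)\big)
\]
is a contraction on the set of $\Psi$ which vanish for $s\geq1/\ep-1$ and satisfy $\|\Psi\|_\cY\leq C\|\Phi\|_\cY$. Take $U'=U+\mathcal G\Psi$, where $\Psi$ is the fixed point.

\bigskip

We apply this result with $M=12+d$, $U=0$ and $\Phi=\cF(0)$. By (3.2.4), we get $U_1=(\Xi_1,z_1)$ with $\|U_1\|_\cX\leq C\ep^\alpha$. The corresponding function $u_1$ solves $\cP u_1=0$, in particular in $4B\times[\ep/2,3\ep]$. From now on, $\cX$ and $\cY$ refer to $M=6$.

Let $u$ correspond to any $U$ in a small ball of $\cX$. On $B\times[\ep/2,3\ep/5]$, we have $-0.3\leq\ep\xi\leq-0.09$. For $\theta\leq0$, we know that $\Xi=0$ and $W\leq Ce^{\theta/2}$, and Sobolev's inequality gives $|z|\leq C\rho^{-1/2}\leq Ce^{\theta/2}$. Therefore
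\[
|u-\overline u|\leq e^{-1/(25\ep)}\quad\text{on }B\times[\ep/2,3\ep/5]\ .
\]
We require $10K_0R^2<1/25$ and apply Proposition 1 on this time interval, with $\widehat u=u$ and $z_0=(\overline u-u)(\cdot,\ep/2)$. Free solutions on consecutive time intervals can be concatenated when their values agree. We thus obtain the following fact.

\medskip

$(\ast)$ \textit{If such a function $u$ is a free solution in $B\times(\ep/2,t_1)$, with $t_1\geq\ep$, then some free solution in $B\times(-\tau_0,t_1)$ joins $u_0$ to $u(\cdot,t_1)$.}

\subsection{Step 5: Make the oscillations collapse}

At time $t=2\ep$, we have $\lambda=1/(2\ep)$, and $\ep\xi=1-x_1/2\in[0.35,0.4]$ on $4B$. Let $\theta(x)$ be the coordinate of $x\in4B$ at this time, defined by $\xi=\theta+\Xi_1$. Put
\[
\Lambda=\inf_{4B}\frac{k(\theta(x))}{2\ep}\ ,\qquad\nu(x)=\frac{k(\theta(x))}{2\ep\Lambda}\ ,\qquad\phi(x)=\phi(\theta(x))\ ,\qquad N=\Lambda^\iota\ .
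\]
Since $k\asymp k_*$, we have $\Lambda\geq e^{1/(20\ep)}$ and $1\leq\nu\leq Ce^{4R/\ep}$.

We write $f_1\lesssim f_2$ if $f_1\leq N^Cf_2$ for small $\ep$, with an exponent $C$ which depends only on $d$ and $p$. This notation is used finitely many times. We choose $\iota=\iota(d,p)>0$ so small that all these factors $N^C$ are less than $\Lambda^{\alpha/10}$. We then fix $R$ with $4R<\iota/20$. Thus $\nu\leq N$ and $1/\ep\leq N$ for small $\ep$.

In Steps 5 and 6, we replace $x$, $t$, $u$ by $\Lambda x$, $\Lambda^2(t-2\ep)$, $\Lambda^{-\alpha}u$, keeping the same names, and $\nabla$ is the gradient in the new $x$. The ball $B$ has now radius $\Lambda R$, and the target is $u_\star=\Lambda^{-\alpha}u_T(\cdot/\Lambda)$. Set
\[
A=\nu^\alpha S(\phi)\ ,\qquad A_H=\nu^\alpha H(\nu^2t,\phi)\ .
\]
By (2.3), (3.1.2) and the bound $|\D(U_1)|\leq C$, we have on $4B$, for $|t|\leq2N^4$,
\begin{equation}
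|\nabla\phi+\nu\mathbf e_1|+|\nabla^2\phi|+|\nabla\nu|+|\nabla^2\nu|+|u_1-A|\lesssim\Lambda^{-1}\ ,\tag{3.5.1}
\end{equation}
where $\mathbf e_1=(1,0,\dots,0)$. For the last term, note that the coordinate $\theta$ of a point $x$ moves by $\lesssim\Lambda^{-2}$ during this time.

Let $Q=3B\times(-N^4,N)$, $e(t)=e^{\eta\min(t,0)}$ and $|f|_*=\sup_Q|f|/e$.

\bigskip

Proposition 8 .- \textit{Let $u'$ be continuous on $\overline Q$, with $|u'-A_H|\leq\Lambda^{-\alpha/2}$ and $|\cP u'|_*\leq\Lambda^{-\alpha/2}$. There is a free solution $u''$ in $Q$, continuous on $\overline Q$, such that $|u''-u'|_*\lesssim|\cP u'|_*$.}

\bigskip

Proof .- Let $a=pA_H^{p-1}$. By the contraction principle, it suffices to construct a linear map $f\mapsto v$ with
\begin{equation}
\partial_tv-\Delta v-av=f\ \text{ in }Q\ ,\qquad|v|_*\lesssim|f|_*\ .\tag{3.5.2}
\end{equation}
We work for $-N^4-1<t<N$, extending $f$ by zero.

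First freeze the potential at a point $y\in4B$, that is, consider on $\R^d$
\[
a_y(x,t)=p\nu(y)^2H^{p-1}\big(\nu(y)^2t,\ \phi(y)-\nu(y)(x_1-y_1)\big)\ .
\]
Let $a_y^-$ be its limit as $t\to-\infty$. By Proposition 5, there is $t_y=-C\nu(y)^{-2}$ such that
\[
\int_{-\infty}^{t_y}\|a_y-a_y^-\|_\infty\,dt\leq\frac12\ ,\qquad\int_{t_y}^{+\infty}\|a_y\|_\infty\,dt\leq C\ .
\]
The operator $\Delta+a_y^-$ is self-adjoint. For $t\leq t_y$, solve the equation with potential $a_y^-$ forward on the spectral subspace of $(-\infty,\eta]$, and backward on its orthogonal complement, with zero data. Then $\sup e^{-\eta t}\|v\|_{L^2}\leq\int e^{-\eta t}\|f\|_{L^2}dt$. A Neumann series replaces $a_y^-$ by $a_y$. After $t_y$, we continue forward. With the energy identity, we obtain a solution for the potential $a_y$ such that
\[
\|v/e\|_{L^2(dt;H^1(\R^d))}\leq N^{C_1}\|f/e\|_{L^2(dt;L^2(\R^d))}\ ,
\]
where $C_1$ is an absolute constant.

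Now cover $\frac72B$ by a grid of cubes of side $N^{C_1+1}$. Measure sources on $\frac72B$ by the maximum, over the cubes, of the space-time $L^2$ norm of $f/e$. For each cube, solve the problem frozen at its center, with the source restricted to the cube. Multiply the solution by a cut-off equal to $1$ on the cube and supported in the doubled cube, and add the results.

By (3.5.1), $|a-a_y|\lesssim\Lambda^{-1}$ on each doubled cube. The derivatives of the cut-offs are $O(N^{-C_1-1})$, and the doubled cubes have bounded overlap. So the error operator has norm at most $1/2$, and a second Neumann series gives an exact solution on $\frac72B$. Since $|a|\leq CN^2$, interior estimates at the scale $1/N$ give continuity on $\overline Q$ and the bound in (3.5.2).

\bigskip

We use Proposition 8 twice. First take $u'=u_1+A_H-A$. By (3.5.1) and Proposition 5,
\[
\big|(\partial_t-\Delta)(A_H-A)-(A_H^p-A^p)\big|_*\lesssim\Lambda^{-1}\ .
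\]
The polynomial $u_1^p+A_H^p-A^p-(u')^p$ is a multiple of $(u_1-A)(A_H-A)$. Hence $|\cP u'|_*\lesssim\Lambda^{-1}$. We get a free solution $u_2$ in $Q$ with
\[
|u_2-u_1|_*\lesssim1\ ,\qquad|u_2-A_H|\lesssim\Lambda^{-1}\ .
\]
Its final value $y=u_2(\cdot,N)$, extended by zero outside $3B$, satisfies $|y|\lesssim\Lambda^{-1}$.

Next we use $G$ to insert the target and to cancel the low frequencies of $y$. Let
\[
\psi=u_\star-e^{\sqrt\Lambda\,\Delta}y\ ,\qquad u'=u_2+\psi\,G(\nu^2t,\phi)\ .
\]
Since $\alpha\leq1$, we have $|\psi|\lesssim\Lambda^{-\alpha}$ and $|\nabla\psi|+|\Delta\psi|\lesssim\Lambda^{-\alpha-1/4}$. The equation for $G$ and (3.5.1) give
\[
|\cP u'|_*\lesssim\Lambda^{-\alpha-1/4}+\Lambda^{-\alpha-1}+\Lambda^{-2\alpha}\lesssim\Lambda^{-5\alpha/4}\ .
\]
We get a free solution $u_3$ in $Q$ such that $|u_3|\leq CN^\alpha$ and
\begin{equation}
|u_3-u_1|_*\lesssim1\ ,\qquad\big|u_3(\cdot,N)-u_\star-(y-e^{\sqrt\Lambda\,\Delta}y)\big|\lesssim\Lambda^{-5\alpha/4}\ .\tag{3.5.3}
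\end{equation}

\subsection{Step 6: Connect the two solutions}

Let $v=u_3-u_1$. Both solutions are bounded by $CN^\alpha$. By (3.5.3) and interior estimates, the derivatives of $v$ of order $j$ are bounded by $\Lambda^{C_j}e^{\eta t}$ on $\frac52B\times(-N^4+1,-N/2)$. Let $\zeta$ be a cut-off supported in this set, with bounded derivatives, and equal to $1$ on $2B\times[-N^4/2,-N]$.

Through (3.1.1) and (3.1.2), the function $u_1+\zeta v$ corresponds to a pair $U_2=(\Xi_1,z_2)$, where $z_2-z_1$ is extended periodically in $x'$. Let $\zeta_1(t)$ be a cut-off equal to $1$ for $t\leq-N^4/2$ and to $0$ for $t\geq-N^4/3$. Put $\Phi=\zeta_1\cF(U_2)$. We claim that
\begin{equation}
\|U_2-U_1\|_\cX\leq\Lambda^Ce^{-\eta N/2}\ ,\qquad\|\Phi\|_\cY\leq\Lambda^Ce^{-\eta N^4/3}\ .\tag{3.6.1}
\end{equation}
Indeed, $e^{\gamma_\ell}$, $\rho^{\pm1}$, $k$ and $1/\ep$ are bounded by powers of $\Lambda$. For $M=6$, the norms involve at most $12$ derivatives in $(s,x')$ of $\D(U_2-U_1)$ and of $\Phi$, and $d$ more derivatives make the Fourier series summable. These functions involve $\Xi_1$ only through the components of $\D(U_1)$. By the choice of $M$ in the construction of $U_1$, these components have $12+d$ derivatives in $(s,x')$ bounded by powers of $\Lambda$. The chain rule gives (3.6.1).

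Since $N=\Lambda^\iota$, both bounds in (3.6.1) tend to zero with $\ep$. Proposition 7 gives a pair $U_4$ with
\[
\cF(U_4)=(1-\zeta_1)\cF(U_2)\ \text{ for }s\leq1/\ep-2\ ,\qquad\|U_4-U_2\|_\cX\leq\Lambda^Ce^{-\eta N^4/3}\ .
\]
The function $(1-\zeta_1)\cF(U_2)$ vanishes for $t\leq-N^4/2$. It also vanishes at the points which correspond, through $\Xi_1$, to $2B\times[-N^4/2,-N]$. The changes of coordinates defined by $U_2$ and $U_4$ are extremely close. Therefore the function $u_4$ associated with $U_4$ is a free solution in $B$ up to time $-N$, and
\[
|u_4-u_3|\leq e^{-\eta N^4/4}\quad\text{on }B\times\{-N\}\ .
\]
By $(\ast)$, a free solution in $B$ joins $u_0$ to $u_4(\cdot,-N)$.

We continue it on $B\times(-N,N)$ by solving the Dirichlet problem with the boundary values of $u_3$. By the maximum principle, the solution exists and differs from $u_3$ by at most $e^{CN^3-\eta N^4/4}\leq\Lambda^{-2}$. By (3.5.3), its value on $B$ at time $N$ is
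\[
u_\star+(y-e^{\sqrt\Lambda\,\Delta}y)+y'\ ,\qquad|y'|\lesssim\Lambda^{-5\alpha/4}\ .
\]
Extend $y'$ by zero, and solve the Cauchy problem in $\R^d$ with this datum during a time $\Lambda$. The datum is $\lesssim\Lambda^{-\alpha}$, and $\alpha(p-1)=2$. So the solution exists, and the nonlinear term contributes $\lesssim\Lambda^{-\alpha-1}$. Moreover,
\[
|e^{\Lambda\Delta}u_\star-u_\star|\leq C\Lambda^{-\alpha-1}\ ,\qquad\big|e^{\Lambda\Delta}(y-e^{\sqrt\Lambda\,\Delta}y)\big|\leq C\Lambda^{-1/2}\|y\|_\infty\lesssim\Lambda^{-3/2}\ .
\]
The final state thus differs from $u_\star$ by $\lesssim\Lambda^{-5\alpha/4}$.

Return to the variables $(x,t,u)$ of Step 1. We have constructed a free solution in $B$ which starts from $u_0$, lasts at most $\tau_0+2\ep+2/\Lambda$, and ends at uniform distance at most $\Lambda^{\alpha/10-\alpha/4}$ from $u_T$. For small $\ep$, this proves the claim.

\subsection{Step 7: Construct the control}

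We first prove Theorem 2. By the claim with target $0$, followed by Proposition 1 with $\widehat u=0$, a free solution joins $u_0$ to $0$ before time $T/2$. By the claim again, a free solution goes from $0$ to within $\delta$ of $u_T$ in some time $\tau<T/2$. Between the two, we remain at $0$ until time $T-\tau$.

\bigskip

We turn to Theorem 1 $(i)$. Let $B\supset\overline\Omega$ be a ball of radius $R$, and choose $T_1\in(T_0,T)$ with $T-T_1\leq R^2$. By parabolic regularity, $\widehat u(\cdot,T_1)\in C(\overline\Omega)$. By Theorem 2, there is a free solution $Y$ in $\Omega\times(0,T_1)$ which starts from $u_0$ and for which $z_0=(Y-\widehat u)(\cdot,T_1)$ is as small as we wish in $L^\infty(\Omega)$.

Extend $z_0$ and $\widehat u$ by zero to $B$. Apply Proposition 1 on $(T_1,T)$, and set $Y=\widehat u+z$ there. If $\widehat h$ is the control of $\widehat u$, then $Y$ is bounded and
\[
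\cP Y=1_{\omega\times(T_1,T)}\widehat h\ \text{ in }\Omega\times(0,T)\ ,\quad Y(\cdot,0)=u_0\ ,\quad Y(\cdot,T)=\widehat u(\cdot,T)\ .
\]
When $\widehat u$ is a free solution, the same argument gives the boundary version stated after Theorem 2.

It remains to restore the Neumann condition. Let $\zeta(t)$ be smooth, equal to $1$ for $t\leq T_1$ and to $0$ near $T$. Let $\chi\in C_c^\infty(\Omega)$ be equal to $1$ near $\Omega\setminus\omega$. With the Neumann Laplacian $\Delta_{\mathrm N}$, put
\[
Y_0=\zeta\,e^{t\Delta_{\mathrm N}}u_0+(1-\zeta)\widehat u\ ,\qquad u=Y_0+\chi\,(Y-Y_0)\ .
\]
Then $u$ satisfies the boundary, initial and final conditions. The function $Y-Y_0$ is bounded, vanishes at $t=0$, and solves the heat equation with a bounded source. Its gradient is therefore bounded on $\mathrm{supp}\,\chi\times(0,T)$. So $h=\cP u$ is bounded, and it vanishes outside $\omega\times(0,T)$. This proves $(i)$.

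For $(ii)$, let $\widehat u$ be the solution of (1.1) without control which equals $u_T$ at time $T_0$. If $T_0$ is close enough to $T$, it is bounded on $(T_0,T)$ and $\|\widehat u(\cdot,T)-u_T\|_{L^\infty(\Omega)}\leq\delta$. We apply $(i)$ to $\widehat u$, and Theorem 1 is proved.

\end{document}
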